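\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sB}{\mathcal B}
\newcommand{\sF}{\mathcal F}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Dihedral instantons and self-dual metrics]{Dihedral gravitational instantons as Euclidean limits and self-dual metrics without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deform the ALF gravitational instantons of type $D_k$ to self-dual metrics on $k\CP^2$ with a cone singularity along $\RP^2$, given by elliptic integrals for every cone angle up to $2\pi$. It follows that every ALF gravitational instanton is a small angle limit of self-dual edge-cone metrics. At angle $2\pi$ and for $k\geq4$, we obtain explicit smooth self-dual metrics with no conformal vector fields.
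\end{abstract}

\maketitle

\section{Introduction}

Abelian monopoles give rise to two well-known families of four-dimensional metrics. On $\R^3$ they produce the ALF gravitational instantons of cyclic type, and on hyperbolic space they produce LeBrun's self-dual metrics on the connected sums $k\CP^2$ \cite{LeB}. Atiyah and LeBrun \cite{AL} joined the two families by self-dual metrics with an edge-cone singularity, the instanton appearing as the cone angle tends to zero. They obtained the Atiyah--Hitchin manifold in the same way from Hitchin's Einstein metrics \cite{Hit}, and asked which gravitational instantons arise as such limits. Here we construct the compact counterparts of the remaining ALF spaces, those of dihedral type $D_k$.

Given $k$ points $x_i$ in the space of curvature $-t^2$, we consider the elliptic discs which satisfy one equation between elliptic integrals. For every $0<t\leq1$ they form a four-manifold which closes up to $k\CP^2$ and carries a self-dual metric with cone angle $2\pi t$ along an $\RP^2$. As $t\to0$ this metric converges to the $D_k$ instanton with periods $2\pi(x_i\pm x_j)$ (Theorems \ref{edge}, \ref{limit} and \ref{smooth}). There are two consequences.

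The first concerns the question of Atiyah and LeBrun, which they phrase for Einstein metrics. We answer it for ALF spaces in the self-dual setting (Theorem \ref{all}). Every ALF gravitational instanton is a limit of self-dual edge-cone metrics, while only three non-flat ones are limits of self-dual Einstein metrics with nonzero scalar curvature. We do not treat Einstein metrics which are not self-dual.

The second comes from $t=1$, where the cone disappears. The self-dual metrics on $k\CP^2$ known in closed form \cite{Poon,LeB,Joy} all admit a circle action. For $k\geq4$ ours admit no conformal vector field (Theorem \ref{smooth}), and as far as we know they are the first explicit examples with this property.

The guiding idea is due to Bielawski and Schwachh\"ofer \cite{BS}. They place the hyperbolic and Euclidean minitwistor spaces in one family, in which spectral curves collapse onto the diagonal and the Euclidean data survive as the first order term. We use this family in the opposite direction, to deform a hyperk\"ahler metric away from $t=0$.

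Several ingredients have earlier sources. For $k=0$ our equation describes the Poncelet conics of \cite{Hit}, or the hyperbolic $2$-monopoles of \cite{NR}. For $t=0$ it is a real form of the constraint on spectral curves found in \cite{ChK,CH}; see also \cite{Ion}. The local construction of anti-self-dual structures on hypersurfaces in the space of conics is due to Moraru \cite{Mor} and to Dunajski and Tod \cite{DT}; we include a short proof in the form needed here. Twistor spaces over $k\CP^2$ which are conic bundles over $\PP^2$ were studied algebraically by Campana and Kreu\ss ler \cite{CK}. What is new is the equation for $t>0$ and $k>0$, the proof that it gives a nondegenerate metric everywhere, and the compactification.

\section{Convergence of spaces of conics}

\subsection{Spectral curves and elliptic discs}
Let $t\geq0$. The ball $|x|<1/t$ in $\R^3$ is the Klein model of the space of curvature $-t^2$. Its minitwistor space is an open subset of the quadric $z\cdot z=t^2z_0^2$ in $\PP^3$, where $z\in\C^3$, and $x$ corresponds to the section $z_0=x\cdot z$. Letting $t\to0$ gives the degeneration of $\PP^1\times\PP^1$ to $T\PP^1$ used in \cite{BS}. A centred spectral curve of charge $2$ has an equation $z_0^2=Q(z)$, with $Q$ a real quadratic form, and it covers the conic
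$$B(z)=0,\qquad B=I-t^2Q.$$
We identify quadratic forms with symmetric matrices and require $B>0$. The forms $Q$ and $Q+\mu B$, $t^2\mu<1$, define the same curve. Let $\sB_t$ be the $5$-manifold of equivalence classes. For $t>0$ it is the space of real conics without real points. At $t=0$ all conics have collapsed to $z\cdot z=0$, and $\sB_0$ is the space of real quartics on this conic. The normalisation $\tr Q=0$ makes the $\sB_t$ an analytic family.

Each class also has a unique representative with $Q\geq0$ and $\det Q=0$. It is determined by the elliptic disc $E=\{x:xx^T\leq Q\}$, which is centred at $0$ and lies in the ball. We call $E$ a \emph{needle} if it is a segment or a point.

For any representative $Q$ and any $x$ in the ball, let $s(x)$ be the least $s$ with
\begin{equation}\label{pencil}
Q-xx^T+s(I-t^2xx^T)\geq0 .
\end{equation}
Put $P(s)=(1+t^2s)\det(Q+sI)$ and
\begin{equation}\label{vm}
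v(x)=\int_{s(x)}^\infty\frac{ds}{\sqrt{P(s)}},\qquad
m=\int_0^1\frac{d\tau}{\sqrt{(1-\tau)\det(I-t^2\tau Q)}} .
\end{equation}
Then $m=2$ for $t=0$, and $tm=\int_{-\infty}^{-1/t^2}P^{-1/2}ds$ for $t>0$. Replacing $Q$ by $Q+\mu B$ divides both $v$ and $m$ by $1-t^2\mu$.

The function $v$ is continuous with values in $(0,\infty]$. We have $v(x)\leq v(0)$, with equality exactly when $x\in E$, and $v(x)=\infty$ exactly when $E$ is a needle containing $x$. Moreover $v(x)$ is analytic in $(Q,t)$ where $x\notin E$, and $v(0)$ is analytic where $E$ is not a needle. At the upper limit of integration, this is seen by taking $\sqrt{t^2+1/s}$ as the variable.

\subsection{A family of hypersurfaces}\label{sheets}
Fix $k\geq1$ and nonzero, pairwise linearly independent points $x_1,\dots,x_k$ in the ball. Put $x_0=0$, $s_j=s(x_j)$, $v_j=v(x_j)$, and
\begin{equation}\label{W}
W_j=m+\sum_{i=1}^kv_i-2v_j,\qquad j=0,\dots,k .
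\end{equation}
We shall glue the hypersurfaces $W_j=0$ along the sets where $x_j\in E$. This requires a double cover.

At $s=s(x)$ the form \eqref{pencil} equals $\ell\bar\ell=aa^T+bb^T$ for a complex linear form $\ell=a+ib$. A \emph{sheet} over $x$ is a choice of such an $\ell$ up to a phase. For the representative with $s(x)=0$ we have
$$Q=xx^T+\ell\bar\ell,\qquad \det Q=D^2,\qquad D=\det(x,a,b).$$
Thus the classes with a sheet $\ell\neq0$ form an open subset $\sB_t(x)$ of the manifold $(\C^3-0)/U(1)$. The map $\sB_t(x)\to\sB_t$ is a double cover. It is branched where $a$ and $b$ are dependent, which, for $E$ not a needle, means $x\in\partial E$. For $x\notin E$ the two sheets are distinguished by the sign of $D$.

Let $\tilde v(x)=v(x)$ if $D\geq0$, and $\tilde v(x)=2v(0)-v(x)$ if $D\leq0$. Suppose that $D$ is small and $E$ is not close to a needle. Then $s(0)$ is a simple root of $P$, equal to $-D^2$ times a positive analytic function. Hence
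\begin{equation}\label{signed}
v(0)-\tilde v(x)=D\varphi,\qquad \varphi>0\text{ analytic}.
\end{equation}

\begin{definition}
A point of $N_t$ is a class in $\sB_t$, together with a sheet over each $x_i$, such that either all $D_i\geq0$ and $W_0=0$, or $D_j\leq0$ for one $j\geq1$, the other $D_i$ are positive, and $W_j=0$. All terms of the equation are required to be finite.
\end{definition}

If $W_j=0$ with $j\geq1$, then $v_j>v_i$ for all $i\neq0,j$. If $W_0=0$, then $E$ contains at most one $x_j$. Near a point with $x_j\in E$, both equations read $m+\sum_{i\neq j}v_i-v_0-D_j\varphi=0$. Hence $N_t$ is locally the zero set of one analytic function $W$, on $\sB_t$ or on $\sB_t(x_j)$.

\begin{remark}
The ratio $v/v_0$ is the equilibrium potential of $E$. The equation was suggested by asking that a twisted power of the line bundle $\mathcal L$ of \cite{BS} be trivial on the spectral curve, with Dirac singularities at the $x_i$. Neither interpretation is used in the proofs.
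\end{remark}

\section{Convergence of conformal structures}

\subsection{Two-forms}
Choose an oriented frame of linear forms with $B=Z\bar Z+Z_3^2$. Parameterise the conic by $z(\lambda)$, where $(Z,\bar Z,Z_3)=(-\lambda^2,1,\lambda)$, and write
$$X(\lambda)=dQ(z(\lambda))=\sum_{j=0}^4X_j\lambda^j,\qquad X_{4-j}=(-1)^j\bar X_j .$$
The $X_j$ form a coframe on $\sB_t$, independent of the normalisation of $Q$. We regard a $1$-form $T=\sum T_jX_j$ also as the functional $\mu^j\mapsto T_j$ on quartics in $\mu$, and define
\begin{equation}\label{Om}
\Omega[T](\lambda)=T\left(\frac{X(\lambda)\wedge X(\mu)}{\mu-\lambda}\right)
=\sum_n\lambda^n\sum_{i\leq n<j}T_{i+j-1-n}\,X_i\wedge X_j .
\end{equation}
The first two coefficients are
\begin{equation}\label{Om01}
\begin{aligned}
\Omega_0&=X_0\wedge(T_0X_1+T_1X_2+T_2X_3+T_3X_4),\\
\Omega_1&=X_0\wedge(T_0X_2+T_1X_3+T_2X_4)+X_1\wedge(T_1X_2+T_2X_3+T_3X_4).
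\end{aligned}
\end{equation}

Take $T=dW$ and restrict to $\ker T$. Then $\Omega_3=0$, $\Omega_2=\bar\Omega_0$, and $\Omega_1$ is imaginary. Multiplying the argument of $T$ in \eqref{Om} by a linear polynomial in $\mu$ multiplies the result by the same polynomial in $\lambda$, so the construction is covariant under changes of frame. Therefore
$$\Omega(\lambda)=2i\,\omega(z(\lambda)),$$
where $\omega$ is a real $2$-form with values in linear forms. Since $\Omega(\lambda)$ is decomposable, the three components of $\omega$ in an orthonormal frame satisfy $\omega_a\wedge\omega_b=\delta_{ab}\,\omega_1\wedge\omega_1$. Also
\begin{equation}\label{vol}
\Omega_0\wedge\bar\Omega_0\wedge T=\pm\det(T_{i+j})_{0\leq i,j\leq2}\;X_0\wedge\dots\wedge X_4 .
\end{equation}
The determinant is a nonzero constant times $\det T$, the determinant of the quadratic form $u\mapsto T(u^2)$ on real linear forms, relative to $B$.

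Where $\det T\neq0$, the $\omega_a$ are an orthogonal frame of $\Lambda^+$, of length $\sqrt2$, for a unique Riemannian metric. Changing the normalisation of $Q$ multiplies $W$, and so this metric, by a positive function. We write $g_t$ for the metric obtained with $\tr Q=0$.

\subsection{Nondegeneracy}
Let $n$ be a null vector of \eqref{pencil} at $s=s(x)$, of unit length for $G=I-t^2xx^T$. If $x\notin E$, a variation $X$ of $Q$ gives $\delta s(x)=-X(n)$, and
\begin{equation}\label{dv}
dv(X)=\frac{X(n)}{\sqrt{P(s(x))}}-\frac12\int_{s(x)}^\infty\tr\bigl((Q+sI)^{-1}X\bigr)\frac{ds}{\sqrt{P(s)}} .
\end{equation}

\begin{lemma}\label{det}
Every point of $N_t$ has a neighbourhood on which, off the branch locus, $T\neq0$ and $|\det T|\geq c|T|^2$ for some $c>0$.
\end{lemma}

\begin{proof}
Suppose $W_j=0$, and let $u$ be a nonzero linear form with $u(n_j)=0$. The variation $X=u^2$ does not change $s_j$. Thus \eqref{dv} holds for $v_j$ without its first term, also when $j=0$. If some $x_i$ is interior to $E$ we take $j=0$. The variation keeps $x_i$ in $E$, so $v_i=v_0$ and the same applies to $v_i$.

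The remaining boundary terms in \eqref{dv} are nonnegative, and $dm(u^2)\geq0$ by \eqref{vm}. Put
$$\kappa(s)=\tfrac12u^T(Q+sI)^{-1}u,\qquad \nu(s)=\#\{i\geq1:s_i<s\}-2 .$$
Then
$$T(u^2)\geq-\int_{s_j}^\infty\nu\kappa\,P^{-1/2}ds,\qquad \int_{s_j}^\infty\nu\,P^{-1/2}ds=-m .$$
Let $s_*$ be the second smallest of $s_1,\dots,s_k$, or $\infty$ if $k=1$. Then $\nu<0$ before $s_*$ and $\nu\geq0$ after it, while $\kappa$ is positive and strictly decreasing. Hence
$$T(u^2)\geq\int_{s_j}^\infty|\nu|\,|\kappa-\kappa(s_*)|\,P^{-1/2}ds+m\kappa(s_*)\geq c|u|^2 .$$
The constant is locally uniform, since $s_*-s_j$ is locally bounded below on $N_t$.

Homogeneity gives $T(B)=0$ where $W=0$, so $T$ is trace-free relative to $B$. It is bounded below on a plane, so its eigenvalues are $t_1\geq t_2\geq c'>0$ and $-t_1-t_2$. The claim follows.
\end{proof}

\begin{lemma}\label{branch}
Let $f$ be analytic near a branch point of $\sB_t(x)$. In an analytic frame in which no zero of $\ell\bar\ell$ on the conic lies at $\lambda=\infty$, the form $\Omega[df]$ is analytic near that point.
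\end{lemma}

\begin{proof}
A real line is not tangent to the conic, so $\ell$ has two distinct zeros $\lambda_1,\lambda_2$ on it, depending analytically on $\ell$. Let $\alpha_r$ be the value of $d\ell$ at $z(\lambda_r)$. From $Q=xx^T+\ell\bar\ell$ we get $X(\lambda_r)=\bar\ell(z(\lambda_r))\,\alpha_r$. Hence
$$\Omega[\alpha_r](\lambda)=\frac{X(\lambda)-X(\lambda_r)}{\lambda_r-\lambda}\wedge\alpha_r$$
is analytic, and likewise for $\bar\alpha_r$. The common kernel of these four $1$-forms is the radial direction, on which $X=2\ell\bar\ell\neq0$. Adding a suitable $X_j$ therefore gives an analytic coframe. Now expand $df$ in this coframe and use the linearity of $\Omega$.
\end{proof}

Consider a branch point of $N_t$, and fix the phase of $\ell$ by $b\perp a$, with $b$ small. Here $x\times a\neq0$, because $E$ is not a needle. By \eqref{signed}, the derivative of $W$ in the variable $b$ is nonzero, so $N_t$ is smooth. Since $X(\partial_b)=O(|b|)$, we also get $|T|\geq c/|b|$.

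Modulo $B$ and multiples of $a$, the covering map is $b\mapsto b^2$ in a complex coordinate, so its Jacobian is comparable with $|b|^2$. By Lemma \ref{det}, the form \eqref{vol} is then bounded away from zero. Together with Lemma \ref{branch}, this shows that $g_t$ is analytic and nondegenerate at the branch points too.

\subsection{Integrability}\label{integ}
We claim that the Hessian of $W$, evaluated on quadratic forms $X,X'$, depends only on the quartic $XX'$. This is true for $\det^{-1/2}$, which is a Gaussian integral, and hence for $m$.

For $v(x)$ with $x\notin E$, put $Y=Q+s(x)I$ and $n'=Y^{-1}Gn$. The variation of $n$ is
$$\delta n=-Y^{-1}Xn+X(n)n'+\bigl(X(n,n')-X(n)G(n,n')\bigr)n .$$
Differentiating \eqref{dv} gives an integral of Hessians of $\det^{-1/2}$, plus $P(s(x))^{-1/2}$ times
\begin{multline*}
-\tfrac12\bigl(4n^TXY^{-1}X'n+X(n)\tr Y^{-1}X'+X'(n)\tr Y^{-1}X\bigr)\\
+2\bigl(X(n)X'(n,n')+X'(n)X(n,n')\bigr)+c\,X(n)X'(n),
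\end{multline*}
with $c$ independent of $X,X'$. Up to factors, these three terms are the values at $n$ of the $Y^{-1}$-Laplacian of $XX'$, of its derivative along $n'$, and of $XX'$ itself. The claim for $v(0)$ follows by letting $x\to0$ off the plane of $E$. We write $H(XX')$ for the Hessian.

Let $t>0$ and use $B$ as the variable. Then $W$ is homogeneous of degree $-1$, so $H(BX)=-2T(X)$. Complexify, fix a point $z$ of the conic, and choose linear coordinates in which $z=(0,0,1)$ and the nearby conics through $z$ are
$$B=yy'-cz_2^2,\qquad y=z_1+\mu z_2,\qquad y'=z_3+\mu_1z_1+\mu_2z_2 .$$
On this family, with parameters $c,\mu,\mu_1,\mu_2$, put
$$U=\frac{y'dB-B\,dy'}{z_2}=y'^2d\mu+z_2(c\,dy'-y'dc),\qquad \Psi=dy'\wedge(y'd\mu-z_2dc).$$
Then $dU=2\Psi$ and $dB\wedge U=B\Psi$. Hence
$$d\bigl(T(U)\bigr)=H(B\Psi)+2T(\Psi)=0 .$$
On the conic, $U$ is $dB$ times a rational function whose only pole is a simple one at $z$. By \eqref{Om}, the equations $B(z)=0$ and $T(U)=0$ therefore define on $W=0$ the kernel of $\Omega$ at $z$. So every self-dual null plane is tangent to a totally null surface, along which $z$ is constant. By the Penrose construction \cite{AHS}, $g_t$ is anti-self-dual, and $z$ is a holomorphic map from its twistor space to $\PP^2$. These conclusions extend from a dense open set by analyticity.

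For $t=0$ we use a constant frame. Then $X_j=dQ_j$, where $Q(z(\lambda))=\sum Q_j\lambda^j$, and $\partial T_i/\partial Q_j$ depends only on $i+j$. Formula \eqref{Om01} gives $d\Omega_0=0$. As the frame is arbitrary, $d\omega=0$. We have proved:

\begin{proposition}\label{local}
$N_t$ is an analytic $4$-manifold and $g_t$ is a Riemannian metric on it, both depending analytically on $t\geq0$ and on the $x_i$. The metric is anti-self-dual for $t>0$ and hyperk\"ahler for $t=0$.\hfill$\Box$
\end{proposition}

\section{Behaviour at infinity}

\subsection{Thin discs}\label{thin}
Let $L\geq l$ be the semi-axes of $E$, and put $r=t^{-1}\operatorname{artanh}(tL)$, with $r=L$ if $t=0$.

\begin{lemma}\label{proper}
The function $r$ is proper on $N_t$, locally uniformly in $t$ and the $x_i$. Moreover $l\leq Le^{2-r/2}$ on $N_t$.
\end{lemma}

\begin{proof}
A sequence with $r$ bounded can fail to converge in $N_t$ only if a term of its equation tends to infinity. Then the discs tend to a needle, which contains at most one $x_i$. If it contains none, the equation is $W_0=0$ and $W_0\to-\infty$. If it contains $x_i$, then $W_0,W_i\to-\infty$ and all other $W_j\to+\infty$. Both cases are impossible.

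For $Q=\operatorname{diag}(L^2,l^2,0)$ we have $P(s)\geq s\max(s,l^2)\max(s,L^2)$, so $Lv_0\leq4+2\log(L/l)$. Also $Lm\geq2r$, and $m\leq2v_0$ on $N_t$.
\end{proof}

For large $r$ we change the normalisation to
$$Q=L^2z_3^2+\re(\bar q\zeta^2).$$
Here $(\zeta,z_3)$ is a Euclidean orthonormal frame, $z_3=e\cdot z$, and $q\in\C$ is exponentially small. We redefine $L$ and $r$ accordingly, which changes $r$ by $O(l^2)$. Put $\epsilon=1/L$, $\sigma=tL$ and $h=1-\sigma^2$. Choose the frame as a local function of the unit vector $e$, so that
$$dz_3=\re(\bar\vartheta\zeta),\qquad d\zeta=i\psi\zeta-\vartheta z_3,\qquad |\vartheta|=|de| .$$
We use two kinds of charts $(p,\chi,L)$, with $p,\chi\in\C$ small.

Near a direction not parallel to any $x_i$, we let $p$ be a coordinate on the sphere of vectors $e$, and $\chi=q$.

Near the direction of $x_j$, write $x_j=(\xi,x_3)$ in the frame, so that $\xi$ is a coordinate on the sphere. Completing the square in $z_3$ in \eqref{pencil} leaves
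$$s|\zeta|^2+\re(\bar q\zeta^2)-\gamma^2(\re\bar\xi\zeta)^2,\qquad \gamma^{-2}=\frac1{1+t^2s}-\frac{x_3^2}{L^2+s}.$$
At $s=s_j$ this is a square $(\im\bar\xi'\zeta)^2$, and the sign of $\xi'$ is the choice of sheet. Define $p,\chi$ by $\gamma\xi=p+\chi$ and $\xi'=p-\chi$. Then
\begin{equation}\label{special}
s_j=|p|^2+|\chi|^2,\qquad q=2p\chi .
\end{equation}
We fix the sign so that $D_j>0$ means $|p|>|\chi|$. These are coordinates on $\sB_t(x_j)$.

Call a function \emph{regular} if it is real-analytic in $(p,\chi,\epsilon,\sigma)$ for $0\leq\sigma\leq1$ and $0\leq\epsilon\leq\epsilon_0<1/\max|x_i|$. Note that $t=\epsilon\sigma$. Call a form regular if it is built from $dp,d\bar p,d\chi,d\bar\chi,dL/L$ with regular coefficients.

We need a standard expansion. If $f$ is analytic near $0$, then for small $s\geq y>0$
$$\int_y^s\frac{f\,ds}{\sqrt{s^2-y^2}}=\alpha\operatorname{arccosh}\frac sy+f_1\sqrt{s^2-y^2},\qquad
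\alpha=\frac1\pi\int_{-y}^y\frac{f\,ds}{\sqrt{y^2-s^2}},$$
where $\alpha$ and $f_1$ are analytic in $y^2$, $s$ and any parameters. In our case
$$L^{-2}P(s)=(1+t^2s)(1+\epsilon^2s)(s^2-|q|^2),$$
and $\alpha$ is a regular function equal to $1$ at $q=0$. Modulo regular functions we obtain
\begin{gather*}
Lv_0\equiv\alpha\log(L^2/|q|),\qquad Lm\equiv2r\alpha,\\
L(v_0-v_i)\equiv-\alpha\log|q|,\qquad L(v_0-\tilde v_j)\equiv\alpha\log|p/\chi| .
\end{gather*}
The third formula is for the $x_i$ away from the axis, and the fourth for $x_j$ in a chart of the second kind, by \eqref{special}. The first follows after rescaling $s$ by $L^2$.

For the second, note that $m-2r\alpha/L$ is an analytic function of $\sigma<1$ and $\epsilon^4|q|^2$ which vanishes at $q=0$. As $\sigma\to1$ the roots $-1/t^2$ and $-L^2$ of $P$ come together. By Cauchy's theorem, the period around them equals the period around $\pm|q|$. Hence the logarithms cancel, and the function is analytic at $\sigma=1$ too.

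For $x_i$ away from the axis, $Lv_i=O(1+|\log L|)$, so $W_i>0$ when $r$ is large. Thus these charts cover the end of $N_t$. In each of them
\begin{equation}\label{F}
F:=LW/\alpha=\log|\chi|^2+2r+(2k-4)\log L+f,\qquad f\text{ regular}.
\end{equation}
Consequently $p$, $\theta=\arg\chi$ and $r$ are coordinates on the end, which is a circle bundle over $\RP^2\times[r_0,\infty)$. Filling it in by a disc bundle gives a compact manifold
$$M_t=N_t\cup\Sigma,\qquad \Sigma=\RP^2 .$$
The set of parameters $(t,x_1,\dots,x_k)$ is connected, and $r_0$ is locally uniform on it. By Lemma \ref{proper} and Ehresmann's theorem, the diffeomorphism type of $(M_t,\Sigma)$ depends only on $k$.

Orient the sphere of vectors $e$ by $\vartheta$. Then $q$ is a fibre coordinate on the square of its tangent bundle. In \eqref{special}, $p$ has a simple positive zero at each of the $2k$ points $\pm x_j/|x_j|$. Hence
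\begin{equation}\label{deg}
\text{the line bundle with fibre coordinate $\chi$ has degree $4-2k$.}
\end{equation}

\begin{proposition}\label{forms}
In both kinds of charts there are regular $2$-forms $R_0,R_1$ such that
\begin{align*}
\sqrt h\,\epsilon^2\,\Omega_0[dF]&=\frac{d\chi}{\chi}\wedge\vartheta+R_0,\\
h\,\epsilon^2\,\Omega_1[dF]&=2\,\frac{d\chi}{\chi}\wedge\frac{dL}{L}-L\,\vartheta\wedge\bar\vartheta+R_1 .
\end{align*}
\end{proposition}

\begin{proof}
Take $Z_3=\sqrt h\,z_3$ and $\zeta=c_1Z+c_2q\bar Z$, where $c_1\pm c_2|q|=(1\mp t^2|q|)^{-1/2}$. With $Dq=dq-2i\psi q$, differentiating $Q$ gives
$$X_0=\tfrac12\bigl(c_1^2Dq+c_2^2q^2\overline{Dq}\bigr),\qquad X_1=L^2\Theta/\sqrt h,\qquad X_2=L^2\Xi/h,$$
where
$$\Theta=c_1(\vartheta-\epsilon^2q\bar\vartheta)+c_2q(\bar\vartheta-\epsilon^2\bar q\vartheta),\qquad
\Xi=2\,dL/L-h\epsilon^2c_1c_2\,d|q|^2 .$$
In particular $\Theta-\vartheta$ is $\epsilon^2q$ times a regular form, and $2dr-(L/h)\Xi$ is regular.

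In a chart of the first kind, $X_0,\Theta$, their conjugates and $\Xi$ are a basis of the regular $1$-forms. By \eqref{F},
$$dF=2\re(T_0X_0+A\Theta)+(L/h+C)\,\Xi,$$
where $A$, $C$ and $T_0X_0-dq/q$ are regular. Thus $T_1=\sqrt h\,\epsilon^2A$ and $T_2=\epsilon+h\epsilon^2C$. Substitution in \eqref{Om01} gives the two formulae.

In a chart of the second kind, define $R_0,R_1$ by the same formulae. Their coefficients are meromorphic, with poles at most along $\chi\bar\chi J=0$, where $J$ is the Jacobian of $(\xi,\xi')\mapsto(\xi,q)$. The previous computation applies where $p\neq0$ and $\chi$ is small, so there are no poles along $\chi\bar\chi=0$.

Next, $2q=\gamma^2\xi^2-\xi'^2$, and $\gamma$ depends on $\xi'$ only through $|\xi'|^2$. Hence $J$ is a positive definite quadratic form in $\xi'$ with regular coefficients. Its complex zero set consists of two smooth hypersurfaces, each containing the real branch points $p=\chi\neq0$. At these points $\ell$ is real and not proportional to $z_3$, so Lemma \ref{branch} applies. It shows that neither hypersurface is a pole.
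\end{proof}

\subsection{The edge}
Let $0<t\leq1$. Near $\sigma=1$ we use $h$ as a coordinate, and $2r+t^{-1}\log h$ is analytic. Put
$$\chi=\rho^{1/t}e^{i\theta},\qquad \varpi=\rho e^{it\theta}.$$
By the implicit function theorem, $F=0$ becomes $h=\rho^2h_1$, with $h_1>0$ analytic in $(p,\chi,\rho^2)$. We rescale and rotate the triple of $2$-forms. Proposition \ref{forms} gives, on $N_t$,
\begin{equation}\label{tilde}
\begin{aligned}
\tilde\Omega_0&:=e^{it\theta}h\epsilon^2\Omega_0[dF]=\sqrt{h_1}\,\bigl(t^{-1}d\varpi\wedge\vartheta+\varpi R_0\bigr),\\
\tilde\Omega_1&:=h\epsilon^2\Omega_1[dF]=i\sigma^{-2}dh\wedge d\theta+\text{a regular form}.
\end{aligned}
\end{equation}
The forms $d\rho^2\wedge d\theta$ and $\rho^2d\theta$ are analytic in $\varpi$, and $d\chi=t^{-1}(\chi/\varpi)\,d\varpi$. Therefore the coefficients of \eqref{tilde} in the coordinates $(p,\varpi)$ are analytic functions of $p$, $\varpi$, $\chi$ and $\chi/\varpi$. At $\rho=0$ the product of $\tilde\Omega_0$ with its conjugate is nonzero, because $\vartheta$ restricts to a coframe on $\Sigma$.

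The metric of this triple is $\det(B)g_t$ times a positive analytic function of $(p,\chi,h)$. So $\det(B)g_t$ is nondegenerate up to $\rho=0$, and has coefficients of the same kind. If $1/t$ is an integer, they are analytic in $(p,\varpi)$.

For any $t<1$, putting $\chi=\chi/\varpi=0$ in the coefficients gives an analytic metric which is invariant under rotations of $\varpi$. The terms omitted are $O(\rho^{1/t-1})$. They are conormal, meaning that the estimate survives differentiation by $\rho\partial_\rho$, $\partial_\theta$ and $\partial_p$. The changes of chart are smooth in $(p,\rho e^{i\theta})$ up to conormal terms of order $\rho^{1/t}$, and cutting these off does not affect the estimate. Passing to normal coordinates about $\Sigma$ for the invariant metric, we obtain:

\begin{theorem}\label{edge}
For $0<t<1$, the metric $\det(B)g_t$ has near each point of $\Sigma$ the form
$$d\rho^2+t^2\rho^2(d\theta+u)^2+g_\Sigma+O(\rho^2)+O(\rho^{1/t-1}),$$
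where $u$ is a $1$-form and $g_\Sigma$ a metric on $\Sigma$, and the errors are conormal. In particular, for $t<1/2$ it is an edge-cone metric of angle $2\pi t$ in the sense of \cite{AL}. If $1/t$ is an integer it is an analytic orbifold metric, and for $t=1$ it is an analytic metric on $M_1$.\hfill$\Box$
\end{theorem}

\subsection{The Euclidean limit}
A gravitational instanton will mean a complete hyperk\"ahler $4$-manifold with faster than quadratic curvature decay. We use the following facts from \cite{Min,CC}; see also \cite[\S3]{Fos}. An ALF instanton is either multi-Taub--NUT or of type $D_k$, $k\geq0$. In the latter case its end is modelled on the quotient by an involution of a Gibbons--Hawking end of charge $2k-4$. For $k\geq1$ the underlying manifold depends only on $k$, is simply connected, and has $b_2=k$ and Euler characteristic $k+1$. An ALF hyperk\"ahler structure is determined up to isometry by its three K\"ahler classes and the length of the circle at infinity. Its three periods cannot all vanish on a class of square $-2$ \cite[Corollary 1.4]{CC}.

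\begin{theorem}\label{limit}
$(N_0,g_0)$ is an ALF gravitational instanton of type $D_k$, with circle of length $2\pi$. Its periods on a set of classes spanning $H_2(N_0,\R)$ are $2\pi(x_i\pm x_j)$. As $t\to0$, the metrics $\det(B)g_t$ converge to $g_0$ smoothly on compact sets.
\end{theorem}

\begin{proof}
The convergence follows from Proposition \ref{local}. Let $t=0$, so that $h=1$ and $r=L$, and put $y=Le$. By \eqref{F}, $\chi$ is exponentially small on the end, and $d\chi/\chi-i\,d\theta+dL$ is regular. Proposition \ref{forms} gives
$$g_0=|dy|^2+d\theta^2+O(L^{-1}),$$
and each derivative of the error gains a factor $L^{-1}$. So $g_0$ is complete, with curvature $O(L^{-3})$. There is one end, and it has type $D_k$ by \eqref{deg}. There is no compact component, since each $Q(z(\lambda))$ is holomorphic for one of the complex structures and would be constant on it. The same proposition shows that
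\begin{equation}\label{tube}
\omega=d\theta\wedge dy+(\text{a form in $p$ and $L$ alone})+O(e^{-cL}).
\end{equation}

The periods are analytic functions on the universal cover of the connected space of parameters $x_i$. It therefore suffices to compute them when all $|x_i|>1$. For a needle $Q=yy^T$ we have
$$v_i=\int_{-1}^1\frac{d\tau}{|\tau y-x_i|}.$$
As a function of $y$, this is the Newtonian potential of the measure $d\lambda/|\lambda|$ on the rays $\{\lambda x_i:|\lambda|\geq1\}$. On the plane $y\cdot x_j=0$ we have $v_j<2$, so $W_j>0$ there. Hence the region $\{W_j<0,\ y\cdot x_j>0\}$ is bounded by an oriented analytic chain $S_j\subset N_0$. The end of $S_j$ is the cylinder $p=0$ in a chart of the second kind.

On needles $X_0=0$, $X_1=L^2\vartheta$ and $X_2=2L\,dL$, and \eqref{Om01} becomes $\omega|_{S_j}=\frac12\,y*dW_j$. Apply Green's formula to $y$ and $W_j$ on the part of the region with $L\leq L_0$. The cap at $L=L_0$ is exponentially small, and the integrand on it has only a logarithmic singularity. With $\hat x_j=x_j/|x_j|$, we get
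$$\int_{S_j\cap\{L\leq L_0\}}\omega=2\pi(L_0\hat x_j-x_j)+o(1).$$
Join the boundary circles of $S_j$ and $S_i$ by the tube over a path from $L_0\hat x_j$ to $\pm L_0\hat x_i$, and orient the pieces so as to obtain a cycle. For $i=j$ we use a path to $-L_0\hat x_j$. By \eqref{tube}, the tube contributes $2\pi L_0(\pm\hat x_i-\hat x_j)+o(1)$, up to sign. The total is independent of $L_0$, and this fixes the signs. Up to orientation, the period is $2\pi(x_j\mp x_i)$. These linear functions of the parameters have rank $k=b_2(N_0)$, so the cycles span.
\end{proof}

\section{The geometry of the compact manifolds}

\subsection{Cone angle $2\pi$}
We now take $t=1$, so that $M_1$ is a compact anti-self-dual manifold. It is simply connected with Euler characteristic $k+2$, because $M_1-\Sigma\cong N_0$. Let $\sZ$ be its twistor space and $\sF=K_\sZ^{-1/2}$. A self-dual $2$-form defines a smooth section of $\sF$, which is holomorphic along the twistor lines. For a real linear form $a$ on $\R^3$, put
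$$\phi_a=(\det B)^{3/2}B^{-1}(a,\omega).$$
Over $N_1$ we have $\phi_a/\phi_b=a(z)/b(z)$, which is meromorphic by \S\ref{integ}. Near $\Sigma$, the form $\phi_a$ is an analytic combination of $\tilde\Omega_1$, $\bar\varpi\tilde\Omega_0$ and the conjugate of the latter. At $e\in\Sigma$ it equals $a(e)$ times a fixed nonzero multiple of $\tilde\Omega_1$.

It follows that $\bar\partial\phi_a=\beta^{0,1}\otimes\phi_a$ for a single real $1$-form $\beta$ on $N_1$, with $d^+\beta=0$. Near any point, $\beta$ is determined by any $\phi_a$ which is nonzero there, so it extends over $\Sigma$. Since $M_1$ is compact and simply connected, $\beta$ is exact. After a common rescaling, the $\phi_a$ are therefore holomorphic sections of $\sF$.

They define the map $z$ to $\PP^2$, which contracts the twistor line over $e\in\Sigma$ to the real point $e$. Their base locus $C$ consists of the two complex structures $\pm\im\tilde\Omega_1$ over each point of $\Sigma$, and is a rational curve double covering $\Sigma$. Along $C$, the bundle $\sF$ is dual to the line spanned by $d\chi\wedge\vartheta$. Hence \eqref{deg} gives
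\begin{equation}\label{FC}
\sF\cdot C=6-2k .
\end{equation}

\begin{theorem}\label{smooth}
With its orientation reversed, each $M_t$ is diffeomorphic to $k\CP^2$. The self-dual conformal structure of $M_1$ contains a metric of positive scalar curvature. If $k\geq4$, then $\dim H^0(\sZ,\sF)=3$ and $M_1$ has no nonzero conformal vector field.
\end{theorem}

\begin{proof}
Choose a metric of constant scalar curvature in the conformal class of $M_1$. If this constant is not positive, every holomorphic section of $\sF$ comes from a parallel $2$-form \cite{Gau}. But $\phi_a$ vanishes at the points of $\Sigma$ with $a(e)=0$, so the constant is positive. By \cite{PP}, a compact simply connected self-dual manifold of positive scalar curvature is diffeomorphic to some $n\CP^2$ if its twistor space contains a real effective divisor of degree two. The Euler characteristic gives $n=k$, and \S\ref{thin} extends this to all $t$.

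Let $k\geq4$ and let $\phi$ be a real section of $\sF$. By \eqref{FC} it vanishes on $C$, so $\phi/\phi_a$ is constant on each twistor line over $\Sigma$. The Jacobian of the holomorphic map $(z,\phi/\phi_a)$ thus vanishes on $\sZ|_\Sigma$. This set has real codimension two. It is nowhere a complex hypersurface, since $z$ is real and nonconstant on it. Hence the Jacobian vanishes identically, and on some open set $\phi/\phi_a$ is a function of $z$.

On each twistor line over $N_1$ we have $\phi=\phi_b$ for some linear form $b$. The resulting map $N_1\to\R^3$ is constant along curves, and the conic moves along these curves. So our function of $z$ agrees with one $b(z)/a(z)$ on a continuous family of conics, and therefore everywhere. Thus the $\phi_a$ span $H^0(\sZ,\sF)$.

A conformal vector field now acts on $\PP^2$, and the map $N_1\to\sB_1$ is equivariant. The field preserves $C$, so it is tangent to $\Sigma$. It also preserves the critical set of $N_1\to\sB_1$, which is the branch locus. By \S\ref{thin}, the closure of this locus meets $\Sigma$ exactly in the $k$ points $[x_j]$, so the field vanishes at them.

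By \eqref{tilde}, $\Sigma$ has the round conformal structure, and a nonzero conformal field on the round $\RP^2$ has only one zero. Hence our field vanishes on $\Sigma$. It then acts trivially on $\RP^2\subset\PP^2$, so on $\PP^2$ and on $\sB_1$. Therefore it is zero.
\end{proof}

\subsection{Gravitational instantons revisited}
By Theorem \ref{limit} and the uniqueness quoted before it, the manifolds $N_0$ realise, up to scale, all $D_k$ instantons whose periods lie in a dense open set. We reach the others by the deformation theory of hyperk\"ahler triples \cite{Don}, \cite[\S2]{Fos}.

Let $\omega$ be the triple of any $D_k$ instanton. The cross-section of the end is a rational homology sphere, so any small change of the K\"ahler classes is represented by a small triple $\eta$ of compactly supported closed forms. The triple $\omega+\eta+da$ is hyperk\"ahler if
$$\eta^++d^+a=\mathcal Q(\eta^-+d^-a),$$
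where $\mathcal Q$ is a pointwise analytic map vanishing to second order. Put $a=d^*u$, with $u$ a triple of self-dual forms. Then $d^+d^*$ is half the scalar Laplacian on the components of $u$.

This Laplacian is an isomorphism from the weighted $C^{2,\alpha}$ functions of order $L^{-1/2}$ to the weighted $C^{0,\alpha}$ functions of order $L^{-5/2}$. Indeed, $L^{-1/2}$ is a barrier at infinity, and the scaled Schauder estimates hold on local covers of the end. The contraction principle gives a solution with $da=O(L^{-5/2})$, which tends to zero with $\eta$. The new triple is ALF with the same circle length. Hence every $D_k$ instanton is a smooth limit of rescaled manifolds $N_0$.

\begin{theorem}\label{all}
Let $N$ be a non-flat ALF gravitational instanton.
\begin{itemize}
\item[(i)] There is a compact pair $(M,\Sigma)$, with $M-\Sigma\cong N$, and a sequence of self-dual edge-cone metrics on it, whose cone angles tend to zero and which converge to $N$ in the pointed smooth sense.
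\item[(ii)] These metrics can be chosen Einstein with nonzero scalar curvature if and only if $N$ is the Taub--NUT space, the Atiyah--Hitchin manifold or its double cover.
\end{itemize}
\end{theorem}

\begin{proof}
For the multi-Taub--NUT spaces and for $D_0$, part (i) is in \cite[\S5]{AL}. For $D_k$, $k\geq1$, it follows from Theorems \ref{edge} and \ref{limit}, the preceding discussion and a diagonal argument.

The Taub--NUT and Atiyah--Hitchin spaces are limits of self-dual Einstein edge-cone metrics by \cite[\S5]{AL}. The double cover of the latter is obtained by passing to the double cover of $S^4$ branched along the edge.

For the converse we may assume that $N$ is simply connected. The argument is of the same kind as Biquard's obstruction \cite{Biq}. Orient the approximating metrics like $N$. Since $N$ is not flat, they are anti-self-dual. So the curvature of $\Lambda^+$ is a universal constant times $s_n\omega_n$, where $s_n\to0$ is the scalar curvature and $\omega_n$ the tautological $2$-form with values in $\Lambda^+$.

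Take a compact smooth domain $K$ onto which $N$ retracts. On $K$ the connections on $\Lambda^+$ converge to the trivial one. Since $H^1(K,\R)=0$, in Coulomb gauge their connection forms satisfy $\|a_n\|_{W^{1,2}}\leq c|s_n|$. A weak limit $a$ of $a_n/s_n$ has $da$ equal to a nonzero multiple of $\omega$. Thus all periods of $N$ vanish, and $N$ has no class of square $-2$. The only such instantons are the three listed.
\end{proof}

\begin{remark}
Three matters are left open. We reach the instantons with two collinear $x_i$ only by approximation, since for these the hypersurface \eqref{W} has to be completed along the needles. We have not shown that every twistor space of \cite{CK} arises from some $M_1$. Finally, the argument for (ii) uses self-duality, and it does not exclude limits of other Einstein edge-cone metrics.
\end{remark}

\end{document}
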